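\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\dv{\operatorname{div}}
\newcommand\supp{\operatorname{supp}}
\newcommand\conv{\operatorname{conv}}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

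\begin{document}

\title[Geometric control in convex domains]
{Geometric control of the wave equation in arbitrary convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a geometric control theorem of Bardos--Lebeau--Rauch type for the Dirichlet wave equation in bounded convex, and more generally semiconvex, domains in $\R^d$. No smoothness of the boundary is assumed. If the boundary is $C^1$, interior or boundary observability holds as soon as every billiard trajectory is controlled. In general it suffices either to control the diffracted rays as well, or to observe also near the points where the normal cone exceeds a certain width. For convex domains the constants are uniform under small Hausdorff perturbations. The proof represents semiclassical measures as superpositions of rays. It rests on a Carleman estimate in the boundary layer, which also gives the sharp bound $C\lambda^2\delta^3$ for the mass of an eigenfunction of frequency $\lambda$ within distance $\delta$ of the boundary.
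\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the observability of waves in a bounded convex domain $\Omega\subset\R^d$, $d\geq2$, whose boundary $\Gamma$ is otherwise arbitrary. Consider solutions of
\[
\Box u=(\pa_t^2-\Delta)u=0,\qquad u|_{\R\times\Gamma}=0,
\]
with finite energy $\cE(u)=\|\pa_tu\|^2_{L^2(\Omega)}+\|\nabla u\|^2_{L^2(\Omega)}$. Given an open set $\omega\subset\R^d$ and $T>0$, we say that interior, resp.\ boundary, observability holds from $\omega$ in time $T$ if
\begin{equation}\label{eq:obs}
\cE(u)\leq C\int_0^T\!\!\int_{\omega\cap\Omega}|\pa_tu|^2\,dx\,dt,
\quad\text{resp.}\quad
\cE(u)\leq C\int_0^T\!\!\int_{\omega\cap\Gamma}|\pa_\nu u|^2\,dS\,dt,
\end{equation}
for all such $u$. By duality these estimates are equivalent to exact controllability from $\omega$, see \cite{Lions}.

For smooth $\Gamma$, Bardos, Lebeau and Rauch \cite{BLR} deduced \eqref{eq:obs} from the geometric control condition, which asks that every ray of Melrose and Sj\"ostrand \cite{MS} reach the observation region. Burq \cite{Burq} lowered the regularity of $\Gamma$ to $C^3$. Burq, Dehman and Le~Rousseau \cite{BDL1,BDL2} lowered it to $C^2$, allowing also $C^1$ metrics and small $W^{2,\infty}$ deformations of the domain. Their proof uses a transport equation for semiclassical measures, first derived by G\'erard and Leichtnam \cite{GL} in convex $C^{1,1}$ domains. All of these results need bounded curvature. A convex boundary, however, may have a dense set of edges and vertices, and the typical one in the sense of Baire is $C^1$ but not $C^2$ \cite[Section~2.7]{Schneider}. Multiplier methods \cite{Lions} do work in convex domains, but under a much stronger hypothesis on $\omega$.

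We remove the smoothness assumption. Our arguments apply to the \emph{semiconvex} domains of Definition~\ref{def:semiconvex}. These include all convex domains, all $C^{1,1}$ domains, and finite transversal intersections of the latter.

To state the result we need to describe the rays. For $x\in\Gamma$ let $N(x)$ be the set of inward unit normals at $x$. In the convex case these are the normals of the supporting hyperplanes. Put
\[
\Sigma_\beta=\{x\in\Gamma:\ \diam N(x)\geq\beta\},\qquad \Sigma=\overline{\textstyle\bigcup_{\beta>0}\Sigma_\beta}.
\]
The sets $\Sigma_\beta$ are closed, and they are empty if $\Gamma$ is $C^1$. For convex $\Omega$ they have Hausdorff dimension at most $d-2$ \cite[Section~2.2]{Schneider}, and for $d=2$ they are finite. On the other hand $\Sigma$ can be all of $\Gamma$.

\begin{Def}\label{def:rays}
Let $I$ be a compact interval. Consider pairs $(x,\xi)$, where $x:I\to\overline\Omega$ is Lipschitz, $\xi:I\to\R^d$ has bounded variation, and the measure $d\xi$ on the interior of $I$ is carried by $\{t:x(t)\in\Gamma\}$.
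\begin{enumerate}
\item The pair is a \emph{billiard trajectory} if $\dot x=\xi$ and $|\xi|=1$ a.e., and the direction $d\xi/|d\xi|$ lies in $N(x(t))$ for $|d\xi|$-a.e.\ $t$.
\item It is an \emph{$\ep$-ray} if $|\dot x-\xi|\leq\ep$ and $||\xi|-1|\leq\ep$ a.e., and $d\xi/|d\xi|$ lies in $N(x(t))$ when $x(t)\notin\Sigma$, and in the linear span of $N(x(t))$ when $x(t)\in\Sigma$.
\item A \emph{generalized ray} is a uniform limit of the curves $x$ of $\ep$-rays as $\ep\to0$.
\end{enumerate}
\end{Def}

Part (i) is the usual law of elastic motion in a convex set, cf.\ Schatzman \cite{Schatzman}. Where $\Gamma$ is $C^1$ it allows specular reflection and gliding. Trajectories need not be determined by their initial data. Parts (ii) and (iii) add diffraction: at an edge only the momentum along the edge is conserved. For smooth corners this is the rule in the propagation theorems of Lebeau \cite{Lebeau} and Vasy \cite{Vasy}.

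In the interior case we say that $\omega$ \emph{controls} a curve $x:[0,T]\to\overline\Omega$ if the curve meets $\omega$. In the boundary case we require a time interval on which $x$ stays in $\omega$ and is not affine. We prove the following.

\begin{thm*}(See Theorem~\ref{thm:obs}.)
Let $\Omega$ be a bounded convex domain, or a connected semiconvex domain. In both the interior and the boundary case:
\begin{enumerate}
\item If $\omega$ controls every billiard trajectory on $[0,T]$, then there is $\beta>0$ such that observability holds in time $T$ from every open set containing $\omega\cup\Sigma_\beta$. In particular, if $\Gamma$ is $C^1$, it holds from $\omega$.
\item If $\omega$ controls every generalized ray on $[0,T]$, then observability holds in time $T$ from $\omega$.
\end{enumerate}
If $\Omega$ is convex, these estimates hold with one constant in all convex domains sufficiently close to $\Omega$ in Hausdorff distance.
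\end{thm*}

The two parts are complementary. A chord joining two vertices, traversed back and forth, is a generalized ray. So the hypothesis of (ii) is very restrictive when vertices are dense. Part (i) says that weak corners, however many there are, need not be treated as diffracting. We do not know whether $\Sigma_\beta$ can be omitted from (i), and we do not claim that the hypothesis of (ii) is necessary. We also do not treat variable coefficients or Neumann conditions.

The main difficulty is that there are no normal coordinates, and possibly no smooth vector fields tangent to $\Gamma$. Thus no tangential calculus is available. We commute $\Box$ with translations by a bounded number of wavelengths instead. These violate the boundary condition, and the error is the trace of $u$ on a translate of $\Gamma$. A Carleman estimate with a convex weight bounds this trace by the local size of $\pa_\nu u$, with a constant that vanishes for tangential translations. The law of reflection is then read off from the correlation between this trace and $\pa_\nu u$.

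The paper is arranged as follows. Section~\ref{sec:domains} collects the geometry, and Section~\ref{sec:layer} proves the boundary layer estimate. In Section~\ref{sec:measures} we derive the transport equation. Its boundary term is analyzed in Section~\ref{sec:points}. Section~\ref{sec:rays} decomposes solutions of the equation into rays, and Section~\ref{sec:obs} proves the main theorems.

What is new is in Sections~\ref{sec:layer}--\ref{sec:points}. Section~\ref{sec:rays} adapts the proof of Ambrosio's superposition principle, see \cite{AC}, to forces that are measures. The passage from measures to \eqref{eq:obs} follows the known scheme of frequency localization, as in \cite{BDL0}, and the compactness and uniqueness argument of \cite{BLR}.

\section{Semiconvex domains}\label{sec:domains}

Fix data $L\geq0$, $c_0>0$ and $Z\in C_c^\infty(\R^d;\R^d)$. If $b$ is $1$-Lipschitz on $\R^d$ and $b-L|x|^2/2$ is concave, let $\pa b(x)$ be the set of $p$ such that
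\begin{equation}\label{eq:super}
b(x+a)\leq b(x)+p\cdot a+L|a|^2/2,\qquad a\in\R^d.
\end{equation}
This is a nonempty compact convex subset of the unit ball.

\begin{Def}\label{def:semiconvex}
A nonempty bounded open set is \emph{semiconvex} if it equals $\{b>0\}$ for such a $b$, and $Z(x)\cdot p\geq1$ whenever $|b(x)|<c_0$ and $p\in\pa b(x)$. We write $\Omega_n\to\Omega$ if these sets are semiconvex with the same data and $b_n\to b$ uniformly.
\end{Def}

If $\Omega$ is convex and contains the ball $B(0,r)$, the signed distance $b$ is concave, and \eqref{eq:super} gives $-x\cdot p\geq r-b(x)$. So we may take $L=0$, $c_0=r/2$, and $Z=-2x/r$ on a large ball. Hausdorff convergence of convex domains then implies $\Omega_n\to\Omega$. For a transversal intersection of $C^{1,1}$ domains one takes the minimum of their defining functions.

Unless indicated otherwise, constants depend only on $d$ and the data. Functions on $\Omega$ are extended by zero.

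Let $x_0\in\Gamma$ and $e=Z(x_0)$. Then $e\cdot\nabla b\geq1/2$ a.e.\ in a ball of fixed radius around $x_0$. Hence $\Gamma=\{b=0\}$ is a Lipschitz graph in the direction $e$ there, and $\Gamma$ has area at most $Cr^{d-1}$ in any ball of radius $r$. Also $\Gamma\subset\supp Z$. We put
\[
N(x)=\{p/|p|:\ p\in\pa b(x)\},\qquad x\in\Gamma.
\]
This is the set of unit vectors in a convex cone, and $Z(x)\cdot\nu\geq1$ for $\nu\in N(x)$. At almost every $x$ it consists of the inward normal $\nu(x)$ alone. By \eqref{eq:super}, if $\Omega_n\to\Omega$, $x_n\to x$ and $p_n\in\pa b_n(x_n)$, then all limit points of $p_n$ lie in $\pa b(x)$. In particular $N$ has closed graph.

It also follows from \eqref{eq:super} that $\Omega$ satisfies a uniform exterior ball condition. By Adolfsson's theorem \cite{Adolfsson}, the Dirichlet Laplacian of a bounded Lipschitz domain with this property has domain $H^2\cap H^1_0$. We use this only to justify integrations by parts.

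\begin{lemma}\label{lemma:trace}
If $a\in\R^d$ and $\delta>0$ are sufficiently small and $w\in H^1_0(\Omega)$, then
\[
\int_{\{x\in\Gamma:\ b(x+a)<\delta\}}|w(x+a)|^2\,dS\leq C\delta\int_{b<\delta}|\nabla w|^2\,dx.
\]
\end{lemma}

\begin{proof}
Work in one of the balls above. The segment $x+a-se$, $0\leq s\leq2\delta$, lies in $\{b<\delta\}$ and ends outside $\Omega$. So $|w(x+a)|^2$ is at most $2\delta$ times the integral of $|e\cdot\nabla w|^2$ along it. The map $(x,s)\mapsto x+a-se$ is injective, with Jacobian $e\cdot\nu\geq1/2$. Integrate in $x$ and sum over a finite cover.
\end{proof}

Next we smooth $b$ by Lieberman's construction \cite{Lieberman}, which preserves the one-sided bound on the Hessian.

\begin{lemma}\label{lemma:rho}
For $0<\delta\leq1$ there is a function $\rho$, smooth near $\overline\Omega$, such that on $\overline\Omega$
\[
\tfrac23(b+\delta)\leq\rho\leq2(b+\delta),\qquad
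|\pa^\alpha\rho|\leq C_\alpha\rho^{1-|\alpha|},\qquad \nabla^2\rho\leq8L,
\]
and $|\nabla\rho|\geq c$ where $\rho\leq c$. The constants are independent of $\delta$.
\end{lemma}

\begin{proof}
Let $\eta$ be an even smooth probability density supported in the unit ball, and put
\[
D(x,r)=\delta+\int b(x-rz/2)\,\eta(z)\,dz.
\]
This is $\frac12$-Lipschitz in $r$, so the equation $\rho=D(x,\rho)$ has a unique solution. It satisfies $|\rho-b-\delta|\leq|\rho|/2$, which gives the first claim. For $r>0$, $D$ is smooth and its derivatives of order $k\geq1$ are $O(r^{1-k})$. Differentiating
\[
(1-D_r)\nabla\rho=\nabla_xD
\]
gives the second claim, and this identity also shows $|\nabla\rho|\leq2$. For $v\in\R^d$ and $s=v\cdot\nabla\rho$,
\[
(1-D_r)\nabla^2\rho(v,v)=\nabla^2_{x,r}D\big((v,s),(v,s)\big)\leq L(|v|+|s|/2)^2\leq4L|v|^2.
\]
Finally, if $\rho(x)$ is small then $|b|<c_0$ on $B(x,\rho/2)$, so $Z(x)\cdot\nabla_xD\geq1-C\rho$.
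\end{proof}

\section{The boundary layer}\label{sec:layer}

Let $X$ be a real vector field and $q$ a real function, both smooth near $\overline\Omega$, and let $v\in H^2\cap H^1_0(\Omega)$. Since $\nabla v$ is normal on $\Gamma$, integration by parts gives the Rellich identity
\begin{equation}\label{eq:identity}
\begin{split}
&2\re\langle\Delta v+qv,\,-2X\cdot\nabla v-(\dv X)v\rangle
=4\re\int\sum_{j,k}\pa_jX_k\,\pa_jv\,\pa_k\bar v\\
&\qquad+\int(2X\cdot\nabla q-\Delta\dv X)|v|^2+2\int_\Gamma X\cdot\nu\,|\pa_\nu v|^2.
\end{split}
\end{equation}
Take $X=Z$ and $q=\lambda^2$. For all real $\lambda$ we obtain
\begin{equation}\label{eq:rellich}
\int_\Gamma|\pa_\nu v|^2\leq C\big(\|v\|_{H^1}^2+\|(\Delta+\lambda^2)v\|^2\big).
\end{equation}

\begin{prop}\label{prop:layer}
Let $u\in H^2\cap H^1_0(\Omega)$, $\lambda\in\R$, $f=(\Delta+\lambda^2)u$ and $0<\delta\leq1$. Then
\[
\delta^{-3}\int_{b<\delta}|u|^2\leq C\Big(\int_\Gamma|\pa_\nu u|^2+\delta\|f\|^2+\delta\|u\|^2+\int_\Omega\frac{\delta}{\delta+b}|\nabla u|^2\Big).
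\]
\end{prop}

\begin{rem}
What matters is that $C$ is independent of $\lambda$. At the scale $\delta\sim1/\lambda$ the last three terms will be negligible, so the mass in the layer is controlled by the normal derivative alone.
\end{rem}

\begin{proof}
Let $\phi=-M\log(\rho/\delta)$, with $M$ to be chosen, and let $v=e^\phi u$. Then
\[
e^\phi f=\big(\Delta v+(\lambda^2+|\nabla\phi|^2)v\big)+\big(-2\nabla\phi\cdot\nabla v-(\Delta\phi)v\big).
\]
So \eqref{eq:identity}, with $X=\nabla\phi$ and $q=\lambda^2+|\nabla\phi|^2$, gives
\[
\|e^\phi f\|^2\geq4\int\nabla^2\phi(\nabla v,\nabla\bar v)
+\int\big(4\nabla^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi\big)|v|^2
+2\int_\Gamma\pa_\nu\phi\,|\pa_\nu v|^2.
\]
By Lemma~\ref{lemma:rho},
\begin{gather*}
\nabla^2\phi\geq M\rho^{-2}\nabla\rho\otimes\nabla\rho-8LM\rho^{-1},\qquad|\Delta^2\phi|\leq CM\rho^{-4},\\
|\nabla v|^2\leq2e^{2\phi}|\nabla u|^2+8M^2\rho^{-2}|v|^2.
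\end{gather*}
Hence the two interior integrals add up to at least
\[
\int\rho^{-4}\big(4M^3|\nabla\rho|^4-CM^3\rho-CM\big)|v|^2-CM\int\rho^{-1}e^{2\phi}|\nabla u|^2,
\]
with $C$ independent of $M$. Choose $c_1$ small and then $M$ large, so that the bracket is at least $1$ where $\rho\leq c_1$. Where $\rho>c_1$, the coefficient of $|v|^2$ is bounded. With $M$ now fixed, $e^\phi$ is bounded on $\Omega$, and $|\nabla\phi|\leq C/\delta$ on $\Gamma$. Therefore
\[
\int\rho^{-4}|v|^2\leq C\Big(\|f\|^2+\|u\|^2+\int\rho^{-1}|\nabla u|^2+\delta^{-1}\int_\Gamma|\pa_\nu u|^2\Big).
\]
On $\{0<b<\delta\}$ we have $\rho\leq4\delta$ and $e^\phi\geq4^{-M}$, and the claim follows.
\end{proof}

\begin{cor}\label{cor:layer}
If $-\Delta u=\lambda^2u$, $u\in H^1_0(\Omega)$ and $0<\delta\leq1$, then
\[
\int_{\dist(x,\Gamma)<\delta}|u|^2\leq C\lambda^2\delta^3\|u\|^2.
\]
\end{cor}

\begin{proof}
Use $b\leq\dist(\cdot,\Gamma)$, Proposition~\ref{prop:layer}, \eqref{eq:rellich} and the Poincar\'e inequality.
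\end{proof}

The whispering gallery modes of the disc, which live at distance $\lambda^{-2/3}$ from the boundary, show that this is sharp. For convex domains the method of Davies \cite{Davies}, which uses only Hardy's inequality, gives $C\lambda^3\delta^3$.

Taking the Fourier transform in $t$, we see that \eqref{eq:rellich} and Proposition~\ref{prop:layer} also hold for functions $w(t,x)$ with compact support in $t$. The integrals are then taken over $t$ as well, and $\Box w$ replaces $f$. Applying this to a cutoff of a solution gives
\begin{equation}\label{eq:hidden}
\int_a^{a+1}\!\!\int_\Gamma|\pa_\nu u|^2\leq C\cE(u),\qquad a\in\R.
\end{equation}
This defines $\pa_\nu u$ for all finite energy solutions. Their extensions by zero satisfy
\begin{equation}\label{eq:jump}
\Box u=-\pa_\nu u\,dS\quad\text{on }\R^{1+d}.
\end{equation}

\section{Semiclassical measures}\label{sec:measures}

Fix $\Omega$. A sequence $u_n$ is \emph{admissible} if there are $\Omega_n\to\Omega$ and $h_n\to0$ with the following properties. We have $\|u_n(t)\|=1$, and $u_n$ is a sum of terms $e^{-it\lambda}\varphi$, where $\varphi$ is a Dirichlet eigenfunction of $\Omega_n$ with eigenvalue $\lambda^2$ and $|\lambda-h_n^{-1}|\leq o(h_n^{-1/2})$. We pass to subsequences freely, and drop the index from $u_n$ and $h_n$. With $G=h\pa_\nu u$, on $\R^d$ we have
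\begin{equation}\label{eq:quasi}
(h^2\Delta+1)u=hG\,dS+r,\qquad\|r(t)\|=o(h^{1/2}),\qquad\|(ih\pa_t-1)u(t)\|=o(1).
\end{equation}
By \eqref{eq:hidden} we may assume that $|G|^2\,dt\,dS$ converges weakly to a measure $\ell$ on $\R\times\Gamma$. It has mass at most $C$ over each unit time interval.

For $\alpha\in C_c^\infty(\R^d)$ write
\[
\check\alpha(\xi)=\int\alpha(y)e^{iy\cdot\xi}\,dy,\qquad
Av(x)=\check\alpha(hD)v(x)=\int\alpha(y)v(x+hy)\,dy.
\]
The area bound and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:crude}
\|Av\|_{L^2(\Gamma_n)}\leq C_\alpha h^{-1/2}\|v\|_{L^2(\R^d)}.
\end{equation}
Let $\mu\geq0$ be a semiclassical measure of the sequence, as in \cite{GL}. Thus
\[
\langle\chi Au,u\rangle\to\int\chi(t,x)\check\alpha(\xi)\,d\mu,\qquad\chi\in C_c^\infty(\R^{1+d}).
\]
Since $h\nabla u$ is bounded in $L^2$, the measures $|u|^2\,dt\,dx$ converge to the projection of $\mu$. So the $t$-marginal of $\mu$ is Lebesgue measure. By \eqref{eq:quasi} and the dual of \eqref{eq:crude}, $A(h^2\Delta+1)u\to0$ in $L^2_{\rm loc}$. Hence $\mu$ is carried by $\R\times\overline\Omega\times S^{d-1}$. We call $(\mu,\ell)$ an \emph{admissible pair}.

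For a compact set $N\subset S^{d-1}$ let $g_N(y)=\max_{\nu\in N}(\nu\cdot y)_+$. The function $g_{N(x)}(y)$ is upper semicontinuous on $\Gamma\times\R^d$.

\begin{lemma}\label{lemma:translate}
Let $\chi\in C_c^\infty(\R^{1+d})$ be real and let $Y\subset\R^d$ be compact. Suppose that $g_{N(x)}(y)<s$ whenever $y\in Y$, $x\in\Gamma$ and $(t,x)\in\supp\chi$. Then
\[
\limsup_{n\to\infty}\,\sup_{y\in Y}\int_{\R\times\Gamma_n}\chi^2\,|u(t,x+hy)|^2\,dS\,dt\leq Cs^2(1+s)^2\int\chi^2\,d\ell.
\]
\end{lemma}

\begin{proof}
Put $w=\chi u$. In $L^2(\R\times\Omega_n)$ the functions $w$, $h\nabla w$ and $h\Box w$ are bounded, and $(h^2\Delta+1)w=o(h^{1/2})$. Proposition~\ref{prop:layer} gives
\begin{equation}\label{eq:L1}
h^2\delta^{-3}\int_{b_n<\delta}|w|^2\leq C\int\chi^2|G|^2+O(\delta)+C\int\frac{\delta}{\delta+b_n}|h\nabla w|^2.
\end{equation}
Pairing $(h^2\Delta+1)w$ with $\zeta^2w$, where $\zeta=\min(1,(2-b_n/\delta)_+)$, gives
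\begin{equation}\label{eq:L2}
\int_{b_n<\delta}|h\nabla w|^2\leq C(1+h^2\delta^{-2})\int_{b_n<2\delta}|w|^2+o(h).
\end{equation}
The right side of \eqref{eq:L1} is bounded. So these two estimates show that the integral of $|h\nabla w|^2$ over $\{b_n<h^{3/4}\}$ is $O(h^{1/4})$. For $\delta=2sh$ the last term of \eqref{eq:L1} therefore tends to zero. Using \eqref{eq:L1} and \eqref{eq:L2} once more,
\[
\int_{b_n<sh}|h\nabla w|^2\leq Ch(s+s^3)\int\chi^2\,d\ell+o(h).
\]

By \eqref{eq:super} and the convergence of the superdifferentials, for large $n$ we have $b_n(x+hy)<sh$ whenever $x\in\Gamma_n$, $y\in Y$ and $(t,x+hy)\in\supp\chi$. Lemma~\ref{lemma:trace}, with $\delta=sh$, now proves the claim with $\chi(t,x+hy)$ in place of $\chi(t,x)$. In particular, taking $\chi$ independent of $x$ on a large ball, we see that $u(t,x+hy)$ is bounded in $L^2_{\rm loc}(\R;L^2(\Gamma_n))$. So changing the argument of $\chi$ costs $O(h)$.
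\end{proof}

The boundary term of the transport equation will be encoded by the correlation of $u(t,x+hy)$ with $G(t,x)$. As motivation, for the standing wave $u=e^{-it/h}\sin(x/h)$ on a half-line this correlation is $R(y)=1_{y>0}\sin y$. It vanishes when $y$ points out of the domain, and $R''+R$ is the Dirac mass, whose Fourier transform is positive. These two features persist in general, and they are all that we use.

\begin{Def}\label{def:R}
Let $C_1$ be a constant, fixed in the next proof. We let $\cR(N)$ be the set of measurable functions $R$ on $\R^d$ such that
\begin{enumerate}
\item $|R|\leq C_1g_N(1+g_N)$ a.e.;
\item $\int R\,(\Delta+1)\alpha\,dy\geq0$ for all $\alpha\in C_c^\infty$ with $\check\alpha\geq0$.
\end{enumerate}
To $R$ we associate a function $F$ and a tempered distribution $B$ by
\[
F(y)=\frac i2\big(R(y)-\overline{R(-y)}\big),\qquad\langle B,\check\alpha\rangle=\int\alpha F\,dy.
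\]
\end{Def}

By the Bochner--Schwartz theorem, (ii) says that $(\Delta+1)R$ is the Fourier transform of a nonnegative measure. In particular it is unchanged when $y$ is replaced by $-y$ and the complex conjugate is taken. Hence $(\Delta+1)F=0$. So $B$ is a real distribution supported in $S^{d-1}$, and $F(y)=\langle B,e^{iy\cdot\xi}\rangle$ is real analytic.

\begin{prop}\label{prop:transport}
Let $(\mu,\ell)$ be an admissible pair. There is a measurable family $R_z\in\cR(N(x))$, defined for $\ell$-a.e.\ $z=(t,x)$, such that
\begin{equation}\label{eq:transport}
\int(\pa_t+\xi\cdot\nabla_x)a\,d\mu+\int\langle B_z,a(z,\cdot)\rangle\,d\ell(z)=0,\qquad a\in C_c^\infty(\R^{1+2d}).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lemma:translate}, the measures
\[
u(t,x+hy)\,\overline{G(t,x)}\,dt\,dS(x)\,dy
\]
are locally bounded. Take a weak limit. On any open set of $(z,y)$ where $g_{N(x)}(y)<s$, the same lemma and the Cauchy--Schwarz inequality bound its absolute value by $C_1s(1+s)\,d\ell\,dy$. By upper semicontinuity the limit is $R_z(y)\,d\ell\,dy$, with $R_z$ satisfying (i).

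For (ii), let $\check\alpha\geq0$ and let $\chi$ be real. By \eqref{eq:quasi},
\[
\int\chi^2\int R_z\,(\Delta+1)\alpha\,dy\,d\ell=\lim\int_{\R\times\Gamma_n}\chi^2\,\overline G\,A(hG\,dS+r).
\]
The term containing $r$ tends to zero by \eqref{eq:crude}. The operator $G\mapsto A(hG\,dS)$ on $\Gamma_n$ has kernel $h^{1-d}\alpha((x'-x)/h)$, which is positive semidefinite. By the Schur test its commutator with $\chi$ is $O(h)$ on $L^2(\Gamma_n)$. So the limit is nonnegative. Using a countable dense set of $\alpha$, we get (ii) for $\ell$-a.e.\ $z$.

Finally, by \eqref{eq:jump},
\[
\frac{ih}2\langle[\Box,\chi]Au,u\rangle
=-\frac i2\int_{\R\times\Gamma_n}\big(\chi\,Au\,\overline G-G\,\overline{A^*(\chi u)}\big).
\]
Here $\frac{ih}2[\Box,\chi]=(\pa_t\chi)\,ih\pa_t+\nabla\chi\cdot hD+O(h)$. So the left side tends to
\[
\int\check\alpha\,(\pa_t+\xi\cdot\nabla_x)\chi\,d\mu.
\]
Since $\overline{A^*v(x)}=\int\alpha(y)\overline{v(x-hy)}\,dy$, the right side tends to $-\int\chi\int\alpha F_z\,dy\,d\ell$. This is \eqref{eq:transport} for $a=\chi\check\alpha$. The general case follows by density, as $F_z$ has uniform polynomial growth.
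\end{proof}

\section{Regular and singular points}\label{sec:points}

We now write $B$ as the divergence in $\xi$ of a force. At a point with a single normal, the force is exactly normal and points inward.

\begin{lemma}\label{lemma:regular}
If $R\in\cR(\{\nu\})$, then $B=-\dv(\nu\pi)$ for a measure $\pi\geq0$ on the closed unit ball, of mass at most $C$.
\end{lemma}

\begin{proof}
Write $y=(y',s)$ with $s=\nu\cdot y$. By (i) of Definition~\ref{def:R}, $R$ vanishes for $s<0$, and $|R|\leq C_1s(1+s)$ for $s>0$. Hence $R=-2iF\,1_{s>0}$ and $F(y',0)=0$. As $F$ solves the Helmholtz equation,
\[
(\Delta+1)R=q(y')\otimes\delta_0(s),\qquad q=-2i\,\pa_sF(y',0),\qquad|q|\leq C_1.
\]
By (ii) and Bochner's theorem, $q=\int e^{iy'\cdot\xi'}d\kappa(\xi')$ for a measure $\kappa\geq0$ of mass at most $C_1$. It is supported in $|\xi'|\leq1$, because $B$ is supported in the unit sphere. Put $\tau=(1-|\xi'|^2)^{1/2}$. Then
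\[
F(y)=\frac i2\int e^{iy'\cdot\xi'}\,\frac{\sin(\tau s)}{\tau}\,d\kappa(\xi'),
\]
since both sides are analytic solutions of the Helmholtz equation with the same Cauchy data on $s=0$. Let $\pi$ be the image of $\frac14\kappa\otimes d\theta$, $-1\leq\theta\leq1$, under $(\xi',\theta)\mapsto(\xi',\theta\tau)$. Then $F=is\int e^{iy\cdot\xi}d\pi$, which is the assertion.
\end{proof}

\begin{rem}
Thus $B$ removes mass at $(\xi',-\tau)$ and creates it at $(\xi',\tau)$. This is the boundary term of G\'erard and Leichtnam. Glancing directions, where $\tau=0$, need no separate treatment.
\end{rem}

At a general point we give up the sign, and we smooth in $\xi$. For $0<\ep\leq1$ a superscript $\ep$ denotes convolution in $\xi$ with $\ep^{-d}\eta(\xi/\ep)$, where $\eta$ is as in the proof of Lemma~\ref{lemma:rho}. A superscript $0$ means no convolution.

\begin{lemma}\label{lemma:singular}
If $R\in\cR(N)$ and $0<\ep\leq1$, then $B^\ep=-\dv J$, where $J$ is supported in $|\xi|\leq2\sqrt d$ and takes values in $C\ep^{-d-2}\conv(N\cup-N)$.
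\end{lemma}

\begin{proof}
Let $K=\conv(N\cup-N)$. Apply John's theorem to $K$ in its linear span. This gives orthonormal coordinates and $\beta_1\geq\dots\geq\beta_d\geq0$ such that $K$ contains the ellipsoid with semiaxes $\beta_je_j$, and is contained in $\sqrt d$ times this ellipsoid. By (i) of Definition~\ref{def:R},
\[
|F(y)|\leq C\beta_j|y|(1+|y|)\quad\text{if }y_1=\dots=y_{j-1}=0.
\]
Let $\varphi_j(\xi_j,\dots,\xi_d)$ be the integral of the smooth function $B^\ep$ over $\xi_1,\dots,\xi_{j-1}$. Then $\check\varphi_j$ is the restriction of $F(y)\check\eta(\ep y)$ to the subspace just considered. So $|\varphi_j|\leq C\ep^{-d-2}\beta_j$, while $\varphi_{d+1}=F(0)=0$.

Let $\theta$ be a fixed smooth probability density on $[-1,1]$, and put $\Phi_j=\theta(\xi_1)\cdots\theta(\xi_{j-1})\varphi_j$. Then
\[
B^\ep=\sum_{j=1}^d(\Phi_j-\Phi_{j+1}).
\]
The $j$th term is supported in $[-2,2]^d$ and has integral zero in $\xi_j$. So it equals $-\pa_jJ_j$, with $J_j$ supported in the same cube and $|J_j|\leq C\ep^{-d-2}\beta_j$. Since $\pm\beta_je_j\in K$, the field $J=\sum J_je_j$ has the required properties.
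\end{proof}

The John ellipsoid is a Borel function of $K$, and its axes can be chosen in a Borel way. Thus both constructions depend measurably on $(N,R)$.

\section{Rays}\label{sec:rays}

For $x\in\Gamma$ put
\[
K^+(x)=\conv(N(x)\cup\{0\}),\qquad
K^\pm(x)=\begin{cases}\conv(N(x)\cup-N(x)),&x\in\Sigma,\\K^+(x),&x\notin\Sigma,\end{cases}
\]
and let both sets be $\{0\}$ for $x\notin\Gamma$. Below $K$ stands for either family. It has closed graph, so $k(x,y)=\max_{v\in K(x)}v\cdot y$ is upper semicontinuous.

\begin{lemma}\label{lemma:closed}
On a compact interval $I$, let $x_j\to x$ uniformly and $\xi_j\to\xi$ in $L^1$, and let the measures $m_j\geq0$ converge weakly to $m$. Suppose that $\sigma_j\to0$ and that
\begin{equation}\label{eq:approx}
y\cdot d\xi_j\leq\sup_{|x'-x_j(t)|\leq\sigma_j}k(x',y)\,dm_j,\qquad y\in\R^d.
\end{equation}
Then $d\xi=v\,dm$ in the interior of $I$, with $v(t)\in K(x(t))$.
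\end{lemma}

\begin{proof}
For each continuous $\tilde k\geq k(\cdot,y)$ we may pass to the limit, and get $y\cdot d\xi\leq\tilde k(x(t))\,dm$. Let $\tilde k$ decrease to $k(\cdot,y)$, and let $y$ run over a countable dense set.
\end{proof}

\begin{cor}\label{cor:compact}
Let $(x_j,\xi_j)$ be billiard trajectories on $[1/j,T-1/j]$. Then a subsequence of $x_j$ converges, locally uniformly on $(0,T)$, to the curve of a billiard trajectory on $[0,T]$.
\end{cor}

\begin{proof}
Along a billiard trajectory,
\[
|d\xi|\leq Z(x)\cdot d\xi\leq d\big(Z(x)\cdot\xi\big)+C\,dt.
\]
So the variation of $\xi_j$ is at most $C(1+T)$. Extract a subsequence with $\xi_j$ converging in $L^1_{\rm loc}$, and apply Lemma~\ref{lemma:closed} with $K=K^+$ and $m_j=|d\xi_j|$.
\end{proof}

\begin{prop}\label{prop:super}
Let $I$ be a compact interval and $0\leq\ep\leq1$. Let $\mu\geq0$ be a measure on $\R\times\overline\Omega\times S^{d-1}$ whose $t$-marginal is Lebesgue measure. Suppose that, for $t$ near $I$,
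\[
\pa_t\mu^\ep+\dv_x(\xi\mu)^\ep+\dv_\xi(vp)=0,
\]
where $p\geq0$ is a finite measure with bounded support and $v(t,x,\xi)\in K(x)$. Then there is a probability measure on pairs $(x,\xi)$, with expectation $\EE$, having the following properties. If $K=K^\pm$, it is carried by the $\ep$-rays on $I$. If $K=K^+$ and $\ep=0$, it is carried by the billiard trajectories. For continuous $a(t,x,\xi)$ and $\chi(t,x)$,
\begin{equation}\label{eq:rep}
\EE\int_Ia(t,x(t),\xi(t))\,dt=\int_{t\in I}a\,d\mu^\ep,
\end{equation}
and $\EE\int\chi(t,x(t))^2\,|d\xi|\leq\int_{t\in I}\chi^2\,dp$.
\end{prop}

\begin{proof}
Convolve $\mu^\ep$, $(\xi\mu)^\ep$, $vp$ and $p$ in all variables with a mollifier of small radius $\sigma$. Call the results $\mu_\sigma$, $j_\sigma$, $J_\sigma$ and $p_\sigma$. Their supports in $(x,\xi)$ lie inside a fixed ball $Q$, and
\[
|j_\sigma|\leq\mu_\sigma,\qquad|j_\sigma-\xi\mu_\sigma|\leq(\ep+\sigma)\mu_\sigma,\qquad
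y\cdot J_\sigma\leq\sup_{|x'-x|\leq\sigma}k(x',y)\,p_\sigma.
\]
The density $\varrho=\mu_\sigma+\sigma$ solves the continuity equation with the smooth velocity field $(j_\sigma,J_\sigma)/\varrho$, which vanishes outside $Q$. So the flow of this field transports $\varrho\,1_Q$.

Distribute the initial point according to $\varrho\,1_Q/(1+\sigma|Q|)$. To each integral curve $(x,\xi)$ attach the measure $dm=(p_\sigma/\varrho)(t,x(t),\xi(t))\,dt$. This defines a probability $P_\sigma$ on triples $(x,\xi,m)$ in the Polish space $C(I)\times L^1(I)\times\mathcal M_+(I)$. The triples satisfy $|\dot x|\leq1$, $|d\xi|\leq m$ and \eqref{eq:approx}. Moreover
\begin{equation}\label{eq:mass}
\EE_\sigma\int_I\chi^2\,dm\leq\int_{t\in I}\chi^2p_\sigma.
\end{equation}
Taking $\chi=1$ shows that the family $P_\sigma$ is tight. Let $P$ be a weak limit as $\sigma\to0$.

Every point of $\supp P$ is a limit of such triples. So Lemma~\ref{lemma:closed} gives $d\xi\in K(x)\,dm$, $P$-almost surely. The functional
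\[
\Psi=\int_I\Big((|\dot x-\xi|-\ep)_++(||\xi|-1|-\ep)_++\dist(x,\overline\Omega)\Big)\,dt
\]
is lower semicontinuous on the set where $|\dot x|\leq1$. Also $\EE_\sigma\Psi=O(\sigma)$, by the bound on $j_\sigma-\xi\mu_\sigma$ and the support properties of $\mu_\sigma$. Hence $\Psi=0$ almost surely, and the curves are of the stated type. Finally, \eqref{eq:rep} follows from $\varrho\,1_Q\to\mu^\ep$. The last inequality follows from \eqref{eq:mass} and $|d\xi|\leq m$.
\end{proof}

\section{Propagation and observability}\label{sec:obs}

We first assemble the preceding sections into a propagation theorem.

\begin{thm}\label{thm:prop}
Let $I$ be a compact interval.
\begin{enumerate}
\item Let $(\mu,\ell)$ be an admissible pair and $0<\ep\leq1$. There is a probability measure on $\ep$-rays for which \eqref{eq:rep} holds and
\begin{equation}\label{eq:force}
\EE\int\chi(t,x(t))^2\,|d\xi|\leq C_\ep\int_{t\in I}\chi^2\,d\ell
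\end{equation}
for all continuous $\chi$, with $C_\ep=C\ep^{-d-2}$.
\item Let $(\mu,\ell)$ be a weak limit of admissible pairs $(\mu_j,\ell_j)$. Suppose that $\ell_j(I'\times\Sigma_{1/j})\to0$ for a compact interval $I'$ containing $I$ in its interior. Then there is a probability measure on billiard trajectories for which \eqref{eq:rep} holds with $\ep=0$, and \eqref{eq:force} holds with a constant $C$.
\end{enumerate}
\end{thm}

\begin{rem}
If $\Gamma$ is $C^1$, part (ii) applies to every admissible pair. In particular every semiclassical measure of Dirichlet eigenfunctions in a $C^1$ convex domain is a superposition of billiard trajectories.
\end{rem}

\begin{proof}
For (i), convolve \eqref{eq:transport} in $\xi$. Use Lemma~\ref{lemma:regular} for $x\notin\Sigma$ and Lemma~\ref{lemma:singular} for $x\in\Sigma$. This gives $B_z^\ep=-\dv_\xi(v\pi_z)$ with $v\in K^\pm(x)$, where $\pi_z\geq0$ is supported in a fixed ball and has mass at most $C\ep^{-d-2}$. Apply Proposition~\ref{prop:super} with $p=\pi_z\,d\ell(z)$.

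For (ii), choose a Borel selection $\nu(x)\in N(x)$. Let $\tilde\ell_j$ be the image of the restriction of $\ell_j$ to $I'\times(\Gamma\setminus\Sigma_{1/j})$ under $z\mapsto(z,\nu(x))$. For $x\notin\Sigma_{1/j}$ we have
\[
g_{N(x)}(y)\leq(\nu(x)\cdot y)_++|y|/j.
\]
Let $R^j_z$ be given by Proposition~\ref{prop:transport}. Along a subsequence, $\tilde\ell_j$ converges to a measure $\tilde\ell$, and $R^j_z(y)\,d\tilde\ell_j\,dy$ converges to a measure $R_{z,\nu}(y)\,d\tilde\ell\,dy$. Both conditions of Definition~\ref{def:R} pass to the limit, so $R_{z,\nu}\in\cR(\{\nu\})$ for $\tilde\ell$-a.e.\ $(z,\nu)$. Moreover $\nu\in N(x)$ on $\supp\tilde\ell$, and the projection of $\tilde\ell$ is at most $\ell$.

Now pass to the limit in \eqref{eq:transport}, over the interior of $I'$. The contribution of $\Sigma_{1/j}$ tends to zero by hypothesis. By Lemma~\ref{lemma:regular},
\[
\pa_t\mu+\dv_x(\xi\mu)+\dv_\xi\big(\nu\,\pi_{z,\nu}\,d\tilde\ell\big)=0,
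\]
where the last term is integrated over $\nu$. Let $p$ be the projection of $\pi_{z,\nu}\,d\tilde\ell$ to the variables $(z,\xi)$. Let $v\in K^+(x)$ be the conditional mean of $\nu$. Proposition~\ref{prop:super} now applies with $\ep=0$.
\end{proof}

To treat the two kinds of observation together, let $\cO u$ denote $\pa_tu$ on $\R\times\Omega$ in the interior case, and $\pa_\nu u$ on $\R\times\Gamma$ in the boundary case. For an admissible pair let $O=\mu$ in the first case and $O=\ell$ in the second. Then $\int\chi^2|h\,\cO u|^2\to\int\chi^2\,dO$.

We say that observability is \emph{uniform} if, whenever $\Omega_n\to\Omega$, the estimate \eqref{eq:obs} holds in $\Omega_n$ for all large $n$ with a constant independent of $n$. From now on, constants may depend on $\Omega$, $T$ and the cutoffs.

\begin{lemma}\label{lemma:reduction}
Let $\Omega$ be connected. Suppose that there are a real $\chi\in C_c^\infty((0,T)\times\omega)$ and $c>0$ such that $\int\chi^2\,dO\geq c$ for all admissible pairs. Then uniform observability holds from $\omega$ in time $T$.
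\end{lemma}

\begin{proof}
Let $\Omega_n\to\Omega$. By density it suffices to consider finite sums $u=\sum_\tau e^{-it\tau}\varphi_\tau$, where $\varphi_\tau$ is an eigenfunction of $\Omega_n$ with eigenvalue $\tau^2$. Here $\cE(u)=2\sum\tau^2\|\varphi_\tau\|^2$. Take a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$. For $W\geq1$ and $k\in\R$ put
\[
u_k=\sum_\tau\psi(\tau/W-k)\,e^{-it\tau}\varphi_\tau.
\]
Then $\int\cE(u_k)\,dk=\cE(u)$. With the probability density $\theta=|\check\psi|^2/2\pi$ we also have
\[
\int|\cO u_k(t,x)|^2\,dk=\int\theta(s)\,|\cO u(t+s/W,x)|^2\,ds.
\]
By conservation of energy, or by \eqref{eq:hidden}, it follows that
\[
\int\|\chi\,\cO u_k\|^2\,dk\leq\|\chi\,\cO u\|^2+CW^{-1}\cE(u).
\]

Fix $W$ so that $CW^{-1}\leq c/8$. If $n$ and $|k|$ are large, then
\[
\|\chi\,\cO u_k\|^2\geq(c/4)\,\cE(u_k)
\]
for every $u$. Indeed, a sequence of counterexamples, normalized and conjugated if $k<0$, would be admissible with $h=1/(W|k|)$. It would satisfy $h^2\cE(u_k)\to2$, contradicting the hypothesis. The energy in a bounded range of frequencies is at most $C\int_0^1\|u(t)\|^2dt$. So for large $n$, and for all finite energy solutions in $\Omega_n$,
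\begin{equation}\label{eq:weakobs}
\cE(u)\leq C\|\chi\,\cO u\|^2+C\int_0^1\|u(t)\|^2\,dt.
\end{equation}
Taking $\Omega_n=\Omega$ shows that this also holds in $\Omega$.

Suppose that the conclusion fails. Along a subsequence there are then solutions $u_n$ in $\Omega_n$ with $\cE(u_n)=1$ and $\cO u_n\to0$ in $L^2$ over $(0,T)\times\omega$. A further subsequence converges weakly in $H^1_{\rm loc}(\R^{1+d})$ to some $u$, and $u\neq0$ by \eqref{eq:weakobs}. The limit solves the wave equation in $\Omega$ and vanishes outside $\overline\Omega$. As $\Omega$ is Lipschitz, $u$ is a finite energy Dirichlet solution. It satisfies $\cO u=0$ over $(0,T)\times\omega$; in the boundary case this follows from \eqref{eq:jump}.

Let $\cN_s$ be the space of solutions in $\Omega$ with $\cO u=0$ over $(s,T-s)\times\omega$. These spaces are nonzero and increase with $s$. By \eqref{eq:weakobs} they are finite dimensional for small $s$. So they are constant on some interval of values of $s$. This common space is invariant under small time translations, hence under all of them. It therefore contains a solution $e^{-it\tau}\varphi\neq0$.

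The set $\omega\cap\Omega$, resp.\ $\omega\cap\Gamma$, is nonempty, since otherwise all solutions would lie in $\cN_s$. In the interior case $\varphi$ vanishes on $\omega\cap\Omega$. In the boundary case its extension by zero solves $(\Delta+\tau^2)\varphi=0$ across $\omega\cap\Gamma$. In both cases analyticity and connectedness give $\varphi=0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:obs}
Let $\Omega$ be a connected semiconvex domain, $\omega\subset\R^d$ open and $T>0$. In both the interior and the boundary case:
\begin{enumerate}
\item If $\omega$ controls every billiard trajectory on $[0,T]$, there is $\beta>0$ such that uniform observability holds in time $T$ from every open set $\omega'\supset\omega\cup\Sigma_\beta$.
\item If $\omega$ controls every generalized ray on $[0,T]$, uniform observability holds in time $T$ from $\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
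For a pair $(x,\xi)$ put $\cI_\chi=\int\chi(t,x(t))^2\,dt$ in the interior case, and $\cI_\chi=\int\chi(t,x(t))^2\,|d\xi|$ in the boundary case. Choose real $\chi_j\in C_c^\infty((1/j,T-1/j)\times\omega)$ such that each compact subset of $(0,T)\times\omega$ lies in $\{\chi_j=1\}$ for large $j$.

Suppose that $(x_j,\xi_j)$ are $1/j$-rays on intervals containing $[1/j,T-1/j]$, that $\cI_{\chi_j}(x_j,\xi_j)\to0$, and that $x_j\to x$ locally uniformly. Then $\omega$ does not control $x$. In the interior case, $x$ spends no time in the open set $\omega$. In the boundary case, the variation of $\xi_j$ tends to zero on each compact subinterval of $(0,T)$ on which $x\in\omega$, so $x$ is affine there.

Under the hypothesis of (ii), the Arzel\`a--Ascoli theorem therefore gives a $j$ such that $\cI_{\chi_j}\geq1/j$ for all $1/j$-rays on $[0,T]$. Take expectations in Theorem~\ref{thm:prop}(i), with $\ep=1/j$. This bounds $\int\chi_j^2\,dO$ below by a positive constant independent of the admissible pair. Lemma~\ref{lemma:reduction} proves (ii).

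Under the hypothesis of (i), Corollary~\ref{cor:compact} similarly gives a compact interval $I\subset(0,T)$ and a cutoff $\chi$, supported in $I\times\omega$, such that $\cI_\chi$ has a positive lower bound on the billiard trajectories on $I$. Fix a compact interval $I'\subset(0,T)$ containing $I$ in its interior. We claim that for some $\beta>0$ every admissible pair satisfies
\begin{equation}\label{eq:claim}
\int\chi^2\,dO+\ell(I'\times\Sigma_\beta)\geq\beta.
\end{equation}
If not, take pairs violating this for $\beta=1/j$, and pass to a weak limit. Theorem~\ref{thm:prop}(ii) gives a probability measure on billiard trajectories with $\EE\,\cI_\chi=0$, which is impossible.

Now let $\omega'\supset\omega\cup\Sigma_\beta$ be open. Choose real $\chi',\chi''\in C_c^\infty((0,T)\times\omega')$ with $\chi'=1$ on $I'\times\Sigma_\beta$, and $\chi''=1$ near $\supp\chi\cup\supp\chi'$. In the boundary case \eqref{eq:claim} bounds $\int(\chi'')^2\,d\ell$ below. In the interior case, \eqref{eq:rellich} applied to $\chi'u$ gives
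\[
\int(\chi')^2\,d\ell\leq C\limsup\int(\chi'')^2\big(|h\nabla u|^2+|h\pa_tu|^2\big)=2C\int(\chi'')^2\,d\mu.
\]
The last step uses \eqref{eq:quasi} and an integration by parts. So \eqref{eq:claim} bounds $\int(\chi'')^2\,d\mu$ below. In both cases Lemma~\ref{lemma:reduction} applies to $\omega'$, which proves (i).
\end{proof}

Since Hausdorff convergence of convex domains implies $\Omega_n\to\Omega$, this also proves the last assertion of the theorem in the introduction.

\begin{thebibliography}{99}

\bibitem{Adolfsson}
V.~Adolfsson, \emph{$L^2$-integrability of second order derivatives for Poisson's equation in nonsmooth domains}, Math. Scand. \textbf{70} (1992), 146--160.

\bibitem{AC}
L.~Ambrosio and G.~Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014), 1191--1244.

\bibitem{BLR}
C.~Bardos, G.~Lebeau and J.~Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

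\bibitem{Burq}
N.~Burq, \emph{Contr\^olabilit\'e exacte des ondes dans des ouverts peu r\'eguliers}, Asymptot. Anal. \textbf{14} (1997), 157--191.

\bibitem{BDL0}
N.~Burq, B.~Dehman and J.~Le~Rousseau, \emph{Semi-classical observation suffices for observability: wave and Schr\"odinger equations}, arXiv:2306.00536.

\bibitem{BDL1}
N.~Burq, B.~Dehman and J.~Le~Rousseau, \emph{Measure and continuous vector field at a boundary I: propagation equations and wave observability}, arXiv:2407.02255.

\bibitem{BDL2}
N.~Burq, B.~Dehman and J.~Le~Rousseau, \emph{Measure and continuous vector field at a boundary II: geodesics and support propagation}, arXiv:2407.02259.

\bibitem{Davies}
E.~B. Davies, \emph{Sharp boundary estimates for elliptic operators}, Math. Proc. Cambridge Philos. Soc. \textbf{129} (2000), 165--178.

\bibitem{GL}
P.~G\'erard and \'E.~Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. \textbf{71} (1993), 559--607.

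\bibitem{Lebeau}
G.~Lebeau, \emph{Propagation des ondes dans les vari\'et\'es \`a coins}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997), 429--497.

\bibitem{Lieberman}
G.~M. Lieberman, \emph{Regularized distance and its applications}, Pacific J. Math. \textbf{117} (1985), 329--352.

\bibitem{Lions}
J.-L. Lions, \emph{Contr\^olabilit\'e exacte, perturbations et stabilisation de syst\`emes distribu\'es, Tome 1}, Masson, Paris, 1988.

\bibitem{MS}
R.~B. Melrose and J.~Sj\"ostrand, \emph{Singularities of boundary value problems. I}, Comm. Pure Appl. Math. \textbf{31} (1978), 593--617.

\bibitem{Schatzman}
M.~Schatzman, \emph{A class of nonlinear differential equations of second order in time}, Nonlinear Anal. \textbf{2} (1978), 355--373.

\bibitem{Schneider}
R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Vasy}
A.~Vasy, \emph{Propagation of singularities for the wave equation on manifolds with corners}, Ann. of Math. \textbf{168} (2008), 749--812.

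\end{thebibliography}

\end{document}
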